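\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\title{Sharp $\ell^2$ decoupling for the Lorentzian paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $\ell^2$ decoupling inequality with no power loss is proved for the paraboloid of signature $(n-1,1)$, for all $n \geq 3$ and up to the critical exponent. The pieces are flat, and necessarily depend on the function. In the same range of exponents this determines the Strichartz constant of every Lorentzian torus, up to $\epsilon$-losses. The proof combines narrow decoupling near null hyperplanes with a weighted majority rule for choosing the pieces.
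\end{abstract}

\maketitle

\section{Introduction}

The $\ell^2$ decoupling theorem of Bourgain and Demeter \cite{BD} gives essentially sharp Strichartz inequalities for the Schr\"odinger equation on every flat torus. If the Laplacian is replaced by an operator of indefinite signature, the paraboloid contains lines and decoupling into the usual caps loses a power. The resulting Strichartz inequalities are sharp for some tori, but they cannot distinguish one torus from another. The purpose of this work is to remove the loss in Lorentzian signature, which includes every nondegenerate indefinite form in three variables.

Let
\[ Q(\xi) = \xi_1^2 + \dotsb + \xi_{n-1}^2 - \xi_n^2, \qquad
\mathcal{P}_{\delta} = \{ (\xi,\lambda) \in \mathbb{R}^{n+1} : |\xi| \leq 1, \ |\lambda - Q(\xi)| \leq \delta \}. \]
A \emph{Lorentz ball of radius $\rho$} is a set $\xi_0 + \rho\, g \overline{B(0,1)} \subseteq \mathbb{R}^n$, where $g$ is a linear map preserving $Q$. On such a set, $Q$ is within $\rho^2$ of an affine function. A finite family $\{m_{\omega}\}$ of smooth non-negative functions on $\mathbb{R}^n$ is \emph{admissible at radius $\rho$} if $\sum_{\omega} m_{\omega} \leq 1$ and each $m_{\omega}$ is supported in a Lorentz ball $\omega$ of radius $\rho$. For $F \in L^2(\mathbb{R}^{n+1})$, the function with Fourier transform $m(\xi)\widehat{F}(\xi,\lambda)$ will be written as $mF$.

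For $\widehat{F}$ supported in $\mathcal{P}_{\delta}$, and Euclidean caps $\tau$ of diameter $\delta^{1/2}$, Bourgain and Demeter \cite{BD2} proved that
\begin{equation} \label{old}
\|F\|_p \lesssim_{\epsilon} \delta^{-\frac12 \left( \frac12 - \frac1p \right) - \epsilon} \Big( \sum_{\tau} \|F_{\tau}\|_p^2 \Big)^{1/2}, \qquad 2 \leq p \leq \frac{2(n+1)}{n-1},
\end{equation}
and this is optimal for such caps. For $n=2$ and $p \leq 4$, Guth, Maldague and Oh \cite{GMO} removed the loss by using a fixed family of flat rectangles with logarithmic overlap. Bilinear inequalities for $n=2$ were obtained in \cite{DW,GLX}. To the author's knowledge, no counterpart of the theorem of \cite{GMO} was known for $n \geq 3$. The main result here is the following.

\begin{theorem} \label{main}
Let $n \geq 3$, $2 \leq p \leq \frac{2(n+2)}{n}$, $\epsilon>0$ and $0<\delta \leq 1$. For every $F \in L^2(\mathbb{R}^{n+1})$ with $\widehat{F}$ supported in $\mathcal{P}_{\delta}$, there is a family $\{m_{\omega}\}$, admissible at radius $\delta^{1/2}$, such that
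\begin{equation} \label{maineq}
\|F\|_p \leq C_{n,p,\epsilon}\, \delta^{-\epsilon} \Big( \sum_{\omega} \|m_{\omega}F\|_p^2 \Big)^{1/2}.
\end{equation}
\end{theorem}

The example $\widehat{F} = \chi_{\mathcal{P}_{\delta}}$ shows that the range of $p$ is optimal. The family has to depend on $F$, by Proposition \ref{fixed} below. This does no harm in applications to exponential sums, since $\sum_{\omega} \|m_{\omega}F\|_2^2 \leq \|F\|_2^2$ for every admissible family.

Let $P$ be a real quadratic form of signature $(n-1,1)$, and let $N,T \geq 1$. The Strichartz constant $\mathcal{S}_P(N,T)$ is the best constant in
\[ \Bigg( \frac1T \int_0^T \int_{\mathbb{T}^n} \bigg| \sum_{k \in \mathbb{Z}^n, \, |k| \leq N} a_k e^{2\pi i (k \cdot x + tP(k))} \bigg|^p \, dx \, dt \Bigg)^{1/p} \leq \mathcal{S}_P(N,T) \|a\|_2. \]
In the range of \eqref{old}, the known bound is $\mathcal{S}_P(N,1) \lesssim N^{\frac12 - \frac1p + \epsilon}$, which is sharp if $P$ has a nonzero integer zero \cite{BD2}. See \cite{GT,Wang,GMO} for $n=2$, and \cite{DGG} for long times in the definite case. Define $M_P(N,T)$ to be the largest cardinality of a set $E \subseteq \{ k \in \mathbb{Z}^n : |k| \leq N\}$ with
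\[ |P(k-k')| \leq 1/T \quad \text{for all } k,k' \in E. \]

\begin{theorem} \label{strichartz}
For $n \geq 3$, $2 \leq p \leq \frac{2(n+2)}{n}$ and every $P$ of signature $(n-1,1)$,
\[ M_P(N,T)^{\frac12 - \frac1p} \lesssim_P \mathcal{S}_P(N,T) \lesssim_{P,\epsilon} (NT)^{\epsilon} M_P(N,T)^{\frac12 - \frac1p}. \]
\end{theorem}

\begin{corollary} \label{examples}
Let $n \geq 3$.
\begin{enumerate}
\item If $P$ has integer coefficients and no nonzero integer zero, for example $P(k) = k_1^2+k_2^2-3k_3^2$, then the elliptic bound
\[ \mathcal{S}_P(N,1) \lesssim_{P,\epsilon} N^{\epsilon} \big( 1 + N^{\frac n2 - \frac{n+2}{p}} \big) \]
holds for all $p \geq 2$.
\item For almost every $P$ and $2 \leq p \leq \frac{2(n+2)}{n}$, the constant $\mathcal{S}_P(N,T)$ equals
\[ \left( 1 + \frac{N^{n-2}}{T} \right)^{\frac1n \left( \frac12 - \frac1p \right)} \]
up to factors $C_{P,\epsilon}(NT)^{\epsilon}$ above and below.
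\end{enumerate}
\end{corollary}

The proof takes its starting point from Harris's work on conical averages \cite{Harris}. There, narrow decoupling for the cone is proved for subspaces which may be nearly tangent to it, with the exponent of two dimensions less. It is then combined with Lorentz rescaling and with the method of Du and Zhang \cite{DZ}, in which a weight is carried through the narrow step. In the present problem, the only narrow subspaces which cause trouble are those nearly tangent to the null cone of $Q$, and two curved directions are lost on them. The new difficulty is that different regions of physical space select different tangent hyperplanes, whose flat pieces overlap heavily. This is resolved by treating $|F|^p$ as a weight, and letting the weight choose one null direction at each frequency. For regions in the minority, the cost of flat decoupling is cancelled by the sparsity of their weight. The flat pieces follow \cite{GMO}, the broad-narrow decomposition is that of Bourgain and Guth \cite{BG}, and the broad inequality is the iteration of \cite{BD,BD3} with the intermediate scales retained.

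The argument needs distinct null directions to be non-orthogonal, and nothing is claimed here for other signatures.

\subsection{Notation}

The case $p=2$ is orthogonality, so assume that $n \geq 3$ and $2<p \leq \frac{2(n+2)}{n}$, and let $\frac1r = 1 - \frac2p$. Fix $\epsilon>0$ with $1/\epsilon$ an integer. Implicit constants may depend on $n$, $p$ and $\epsilon$. Let
\[ \Delta_{\rho}(F) = \sup \Big( \sum_{\omega} \|m_{\omega}F\|_p^2 \Big)^{1/2}, \]
where the supremum is over families admissible at radius $\rho$. This is finite by Bernstein's inequality. Splitting each piece into $O(1)$ parts shows that $\Delta_{C\rho}(F) \lesssim_C \Delta_{\rho}(F)$.

The bilinear form of $Q$ is $\langle \cdot, \cdot \rangle$. For $\vartheta \in S^{n-2}$ let $\eta_{\vartheta} = (\vartheta,1)$. The \emph{null coordinates} of $\xi = (\xi',\xi_n)$ in direction $\vartheta$ are
\[ u = \vartheta \cdot \xi' + \xi_n, \qquad v = \vartheta \cdot \xi' - \xi_n = \langle \xi, \eta_{\vartheta} \rangle, \qquad w = \xi' - (\vartheta \cdot \xi')\vartheta, \]
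so that $Q = uv + |w|^2$. The map $(u,v,w) \mapsto (Lu,v/L,w)$ preserves $Q$. Hence
\[ \Omega_{\vartheta,L} = \{ |u| \leq L, \ |v| \leq 1/L, \ |w| \leq 1 \} \]
lies in a Lorentz ball of radius $O(1)$. A \emph{null hyperplane} is a set $\{v=c\}$.

For $K \geq 1$, let $\{\chi_{\tau}\}$ be a smooth partition of unity adapted to the lattice of $K^{-1}$-cubes in $\mathbb{R}^n$. Let $\mathcal{T}_K$ be the set of those $\tau$, called caps, for which $\supp \chi_{\tau}$ meets the closed unit ball, and write $F_{\tau} = \chi_{\tau}F$. Fix a smooth function $\psi$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$.

Let $W_R$ be the multiple of $(1+|z|/R)^{-10n}$ with integral $1$ over $\mathbb{R}^{n+1}$, and define the local averages
\[ [G]_{s,R} = \left( |G|^s \ast W_R \right)^{1/s}, \qquad [G]_R = [G]_{p,R}. \]
The following standard facts will be used.
\begin{enumerate}
\item[(W1)] If $R' \leq R$ then $[[G]_{s,R'}]_{s,R} \sim [G]_{s,R}$. The same holds if the inner average is replaced by the $L^s$ average over balls of radius $R'$.
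\item[(W2)] If $m$ is a bump function adapted to a box or slab whose widths are all $\gtrsim 1/R$, then $[mG]_{s,R} \lesssim [G]_{s,R}$.
\item[(W3)] For each $s$, the function $W_R^{1/s}$ is comparable to one with Fourier support in $B(0,1/R)$. An inequality in $L^s$ which depends only on Fourier supports therefore also holds for $[\cdot]_{s,R}$, provided it survives enlarging the supports by $1/R$.
\end{enumerate}
In particular, if $R \geq K$, and for each $\tau \in \mathcal{T}_K$ the function $g_{\tau}$ has Fourier support in $\supp \chi_{\tau} \times \mathbb{R}$, then interpolation between $s=2$ and $s=\infty$ gives the flat decoupling inequality
\begin{equation} \label{flat}
\Big[ \sum_{\tau} g_{\tau} \Big]_{s,R} \lesssim \Big( \sum_{\tau} [g_{\tau}]_{s,R}^{s'} \Big)^{1/s'}, \qquad 2 \leq s < \infty.
\end{equation}

\section{Narrow decoupling near null hyperplanes} \label{s:narrow}

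The elliptic decoupling theorem will be used in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{BD}}] \label{elliptic}
Let $d \geq 1$, $2 \leq s \leq \frac{2(d+2)}{d}$ and $S \geq 1$. Let $w_j$ be $S^{-1}$-separated points in a fixed bounded subset of $\mathbb{R}^d$. If each $g_j$ has Fourier support in
\[ \{ (w,\lambda) : |w-w_j| \lesssim S^{-1}, \ |\lambda - |w|^2| \lesssim S^{-2} \}, \]
then $\| \sum_j g_j \|_s \lesssim S^{\epsilon} ( \sum_j \|g_j\|_s^2 )^{1/2}$.
\end{theorem}

Near a single null hyperplane, this applies with $d=n-2$.

\begin{lemma} \label{single}
Fix $\vartheta$, $c$, and $S^{-1}$-separated points $w_j$. If each $g_j$ has Fourier support in the part of $\mathcal{P}_{S^{-2}}$ where $|v-c| \lesssim S^{-2}$ and $|w-w_j| \lesssim S^{-1}$, then
\[ \Big\| \sum_j g_j \Big\|_p \lesssim S^{\epsilon} \Big( \sum_j \|g_j\|_p^2 \Big)^{1/2}. \]
The same holds with $[\cdot]_{S^2}$ in place of $\|\cdot\|_p$.
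\end{lemma}

\begin{proof}
On the Fourier supports, $\lambda - cu = |w|^2 + O(S^{-2})$. Take $(u,v,w,\lambda-cu)$ as frequency coordinates, and freeze the two physical variables dual to $u$ and $v$. Since $p \leq \frac{2n}{n-2}$, Theorem \ref{elliptic} applies on each slice, and Minkowski's inequality finishes the proof. The local version follows from (W3).
\end{proof}

In the next section the null hyperplane will vary from one ball to another. For $K \geq 1$ and $S = K^{1/\epsilon}$, this leads to the maximal function
\[ \mathcal{M}_K F = \sup_H \, [m_H F]_{S^2}, \qquad m_H(\xi) = \psi\left( S^2 ( \langle \xi, \eta_{\vartheta} \rangle - c) \right), \]
where the supremum is over all null hyperplanes $H = \{ \langle \xi, \eta_{\vartheta} \rangle = c\}$. The following is the main step of the paper.

\begin{theorem} \label{majority}
Let $K \geq 1$ and $S = K^{1/\epsilon}$. If $\widehat{F}$ is supported in $\mathcal{P}_{S^{-2}}$, then
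\[ \|\mathcal{M}_K F\|_p \lesssim K^{\epsilon} \Delta_{K^{-1/2}}(F) + S^{2\epsilon} \Delta_{1/S}(F). \]
\end{theorem}

\begin{proof}
For $z \in S^2\mathbb{Z}^{n+1}$ let $\|G\|_z = S^{2(n+1)/p}[G]_{S^2}(z)$, so that $\sum_z \|G\|_z^p \sim \|G\|_p^p$. The function $\mathcal{M}_K F$ is essentially constant at scale $S^2$. For each $z$ choose a null hyperplane, with direction $\vartheta_z$ and multiplier $m_z$, which attains the supremum at $z$ up to a factor of $2$. Let $\mu$ be the probability measure on the lattice with $\mu_z$ proportional to $\|m_zF\|_z^p$, and discard the points of mass zero. Then
\begin{equation} \label{dual}
\|\mathcal{M}_K F\|_p^2 \lesssim \Big( \sum_z \|m_zF\|_z^p \Big)^{2/p} = \sum_z \mu_z^{1/r} \|m_zF\|_z^2.
\end{equation}
By H\"older's inequality, for any function $G$ and any set $Z$ of lattice points,
\begin{equation} \label{holder}
\sum_{z \in Z} \mu_z^{1/r} \|G\|_z^2 \lesssim \mu(Z)^{1/r} \|G\|_p^2.
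\end{equation}

For $\tau \in \mathcal{T}_S$, let
\[ Z_{\tau} = \{ z : \supp m_z \cap \supp \chi_{\tau} \neq \emptyset \}, \qquad \pi_{\tau} = \mu(Z_{\tau}). \]
Fix a maximal $K^{-1}$-separated set $\Theta \subseteq S^{n-2}$. Suppose that some ball of radius $K^{-1}$ centred on $S^{n-2}$ contains $\vartheta_z$ for a set of $z \in Z_{\tau}$ of measure greater than $\pi_{\tau}/2$. In this case let $\vartheta_{\tau} \in \Theta$ be within $K^{-1}$ of its centre. If there is no such ball, choose $\vartheta_{\tau} \in \Theta$ arbitrarily. In either case,
\begin{equation} \label{minority}
\mu\{ z' \in Z_{\tau} : |\vartheta_{z'} - \vartheta| \geq K^{-1} \} \geq \pi_{\tau}/2 \quad \text{whenever } |\vartheta - \vartheta_{\tau}| > 3K^{-1}.
\end{equation}
Write $m_zF = G_z + G_z'$, where $G_z$ is the sum of $m_zF_{\tau}$ over the caps with $|\vartheta_{\tau} - \vartheta_z| \leq 3K^{-1}$. The two parts will be estimated separately in \eqref{dual}.

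For the majority part, let $\vartheta \in \Theta$, and let $\{s_{\vartheta,k}\}_k$ be a smooth partition of unity adapted to the slabs $|\langle \xi, \eta_{\vartheta} \rangle - k/K| \leq 1/K$. Define
\[ m_{\vartheta,k} = s_{\vartheta,k} \sum_{\tau : \vartheta_{\tau} = \vartheta} \chi_{\tau}, \qquad \text{so that} \qquad \sum_{\vartheta,k} m_{\vartheta,k} \leq 1. \]
Only $O(1)$ values of $\vartheta$ occur in $G_z$. For each of them, the part of $\supp m_z$ in the unit ball meets $O(1)$ slabs. Therefore $G_z$ is a sum of $O(1)$ terms $m_zm_{\vartheta,k}F$, and (W2) and \eqref{holder} give
\[ \sum_z \mu_z^{1/r} \|G_z\|_z^2 \lesssim \sum_{\vartheta,k} \sum_z \mu_z^{1/r} \|m_{\vartheta,k}F\|_z^2 \lesssim \sum_{\vartheta,k} \|m_{\vartheta,k}F\|_p^2. \]
Split each $m_{\vartheta,k}$ by a smooth partition of unity at scale $K^{-1/2}$ in the variable $w$ of direction $\vartheta$, and apply Lemma \ref{single} with $K^{1/2}$ in place of $S$. Each new multiplier is supported in a translate of $CK^{-1/2}\Omega_{\vartheta,K^{1/2}}$, and together they sum to at most $1$. Hence
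\begin{equation} \label{majbound}
\sum_z \mu_z^{1/r} \|G_z\|_z^2 \lesssim K^{2\epsilon} \Delta_{K^{-1/2}}(F)^2.
\end{equation}

For the minority part, fix $z$ and use null coordinates in direction $\vartheta_z$. Consider the caps with $z \in Z_{\tau}$ and $|\vartheta_{\tau} - \vartheta_z| > 3K^{-1}$. Sort them into classes $\ell$ by rounding the $w$-coordinate of the centre to a lattice of spacing $S^{-1}$. The caps in one class lie within $O(S^{-1})$ of a line parallel to $\eta_{\vartheta_z}$. If $|\vartheta_{z'} - \vartheta_z| \geq K^{-1}$, then
\[ |\langle \eta_{\vartheta_z}, \eta_{\vartheta_{z'}} \rangle| = \tfrac12 |\vartheta_z - \vartheta_{z'}|^2 \geq \tfrac12 K^{-2}. \]
So the line crosses the $O(S^{-1})$-neighbourhood of the hyperplane of $z'$ in a segment of length $O(K^2S^{-1})$, and $z' \in Z_{\tau}$ for only $O(K^2)$ caps $\tau \in \ell$. By \eqref{minority},
\begin{equation} \label{sparse}
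\sum_{\tau \in \ell} \pi_{\tau} \leq 2 \sum_{z' : |\vartheta_{z'} - \vartheta_z| \geq K^{-1}} \mu_{z'} \, \#\{ \tau \in \ell : z' \in Z_{\tau} \} \lesssim K^2.
\end{equation}
Apply Lemma \ref{single} to separate the classes, followed by \eqref{flat} and (W2) inside each class. Since $\frac{2}{p'} = 1 + \frac1r$, H\"older's inequality and \eqref{sparse} give
\begin{align*}
\|G_z'\|_z^2 &\lesssim S^{2\epsilon} \sum_{\ell} \Big( \sum_{\tau \in \ell} \|F_{\tau}\|_z^{p'} \Big)^{2/p'} \\
&\leq S^{2\epsilon} \sum_{\ell} \Big( \sum_{\tau \in \ell} \pi_{\tau} \Big)^{1/r} \sum_{\tau \in \ell} \pi_{\tau}^{-1/r} \|F_{\tau}\|_z^2
\lesssim S^{2\epsilon}K^2 \sum_{\tau : z \in Z_{\tau}} \pi_{\tau}^{-1/r} \|F_{\tau}\|_z^2.
\end{align*}
Here $\pi_{\tau} \geq \mu_z > 0$. Multiply by $\mu_z^{1/r}$ and sum over $z$. For each $\tau$, inequality \eqref{holder} with $Z = Z_{\tau}$ produces a factor $\pi_{\tau}^{1/r}$, which cancels $\pi_{\tau}^{-1/r}$. As $K = S^{\epsilon}$,
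\[ \sum_z \mu_z^{1/r} \|G_z'\|_z^2 \lesssim S^{4\epsilon} \sum_{\tau \in \mathcal{T}_S} \|F_{\tau}\|_p^2 \lesssim S^{4\epsilon} \Delta_{1/S}(F)^2. \]
Together with \eqref{dual} and \eqref{majbound}, this proves the theorem.
\end{proof}

\section{Decoupling via broad inequalities} \label{s:broad}

The broad part will be controlled by the multilinear Kakeya inequality, stated here with weights and after rescaling.

\begin{theorem}[\cite{BCT}, see also \cite{Guth}] \label{kakeya}
Let $m \geq 1$ and $\theta>0$. For $0 \leq i \leq m$, let $\mathbb{T}_i$ be a finite family of infinite tubes of radius $K$ in $\mathbb{R}^{m+1}$, with weights $c_T \geq 0$. Suppose that the unit directions of any $m+1$ tubes, one from each family, have determinant at least $\theta$ in modulus. Then for any ball $B$ of radius $\sim K^2$ and any $\epsilon'>0$,
\[ \frac{1}{|B|} \int_B \prod_{i=0}^m \Big( \sum_{T \in \mathbb{T}_i} c_T \chi_T \Big)^{1/m} \lesssim_{\theta,\epsilon'} K^{\epsilon'} \prod_{i=0}^m \Big( K^{-m} \sum_{T \in \mathbb{T}_i} c_T \Big)^{1/m}. \]
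\end{theorem}

Let $V \subseteq \mathbb{R}^n$ be an affine $m$-plane, parallel to the subspace $V_0$. Say that $G$ is \emph{$R$-concentrated on $V$} if $\widehat{G}$ is supported in the part of $\mathcal{P}_{1/R}$ where $\dist(\xi,V) \leq 3/R$. For $\xi \in V$, let $\xi^* \in V_0$ be defined by $\xi^* \cdot y = \langle \xi, y \rangle$ for all $y \in V_0$, and let
\[ \nu(\xi) = (-2\xi^*,1) \in U := V_0 \times \mathbb{R}. \]
Finally, let
\[ \mathcal{I}_{K,R}G = \Big( \sum_{\tau \in \mathcal{T}_K} [G_{\tau}]_R^2 \Big)^{1/2}. \]
The next lemma says that a broad term decouples into ordinary caps at \emph{some} scale, with a gain.

\begin{lemma} \label{broad}
Let $1 \leq m \leq n$, $\theta>0$ and $J \in \mathbb{N}$. Let $K_0$ be sufficiently large in terms of $\theta$, let $K_j = K_0^{2^j}$, and let $R \geq K_J^2$. Suppose that $G^0, \dotsc, G^m$ are $R$-concentrated on an $m$-plane $V$, that $\widehat{G^i}$ is supported where $|\xi - \xi_i| \lesssim 1/K_0$ for some $\xi_i \in V$, and that
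\[ |\det(\nu(\xi_0), \dotsc, \nu(\xi_m))| \geq \theta. \]
Then, pointwise on $\mathbb{R}^{n+1}$,
\[ \Big[ \prod_{i=0}^m [G^i]_{2,K_0}^{\frac{1}{m+1}} \Big]_R \leq C_{J,\theta} K_0^{-J\epsilon/4} \sum_{j=0}^J \sum_{i=0}^m K_j^{\epsilon}\, \mathcal{I}_{K_j,R}G^i. \]
\end{lemma}

\begin{proof}
Define $q$ and $\alpha$ by
\[ q = \max\left\{ 2, \frac{mp}{m+1} \right\}, \qquad \frac1q = \frac{1-\alpha}{2} + \frac{\alpha}{p}. \]
Then $0 \leq \alpha \leq 1/2$, since $p \leq \frac{2(m+2)}{m}$. Let
\[ A(K,s,R') = \prod_{i=0}^m \Big( \sum_{\tau \in \mathcal{T}_K} [G^i_{\tau}]_{s,R'}^2 \Big)^{\frac{1}{2(m+1)}}. \]
The first step is to show that if $K \geq K_0$, $K^2 \leq R$ and $B = B(z,K^2)$, then
\begin{equation} \label{inflation}
\Big( \frac{1}{|B|} \int_B A(K,q,K)^p \Big)^{1/p} \lesssim_{\theta} K^{\epsilon/4} A(K,q,K^2)(z).
\end{equation}

Consider a nonzero $G^i_{\tau}$, and choose $\xi_{\tau} \in V$ within $O(1/K)$ of $\tau$. The Fourier support of $G^i_{\tau}$ lies within $O(K^{-2})$ of a disc of radius $O(1/K)$, parallel to the orthogonal complement of $\nu(\xi_{\tau})$ in $U$. The dual box $\Pi$ has length $K^2$ in the directions of $\nu(\xi_{\tau})$ and $U^{\perp}$, and length $K$ in the other $m$ directions. Therefore
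\[ h^i_{\tau} := [G^i_{\tau}]_{q,K}^q \lesssim |G^i_{\tau}|^q \ast \phi_{\Pi} \ast W_K, \]
where $\phi_{\Pi}$ is an $L^1$-normalised weight adapted to $\Pi$, with polynomial decay of order $20n$. The right side is essentially constant on translates of $\Pi$. Its average over $CB$ is $\lesssim a_{i,\tau}^q$, where $a_{i,\tau} = [G^i_{\tau}]_{q,K^2}(z)$. It follows that on $B$,
\[ h^i_{\tau} \leq \sum_T c_T \chi_{T \times U^{\perp}}, \qquad K^{-m} \sum_T c_T \lesssim a_{i,\tau}^q, \]
where the sets $T$ are tubes of radius $K$ in $U$, parallel to $\nu(\xi_{\tau})$. For large $K_0$, the tubes belonging to different $i$ have determinants $\gtrsim \theta$. By H\"older's inequality,
\[ \Big( \sum_{\tau} (h^i_{\tau})^{2/q} \Big)^{q/2} \leq \Big( \sum_{\tau} a_{i,\tau}^{2-q} h^i_{\tau} \Big) \Big( \sum_{\tau} a_{i,\tau}^2 \Big)^{\frac q2 - 1}. \]
Raise this to the power $1/m$, multiply over $i$, and apply Theorem \ref{kakeya} in $U$. This gives \eqref{inflation} with the exponent $(m+1)q/m$ in place of $p$. That exponent is at least $p$, so \eqref{inflation} follows.

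By H\"older's inequality,
\[ A(K,q,K^2) \leq A(K,2,K^2)^{1-\alpha} A(K,p,K^2)^{\alpha}. \]
By (W2) and the case $s=2$ of \eqref{flat}, $A(K,2,K^2) \lesssim A(K^2,2,K^2)$. Let $X_j = [A(K_j,2,K_j)]_R$, and let $Y$ be the double sum in the statement. Then (W1), the inequalities of H\"older and Minkowski, and \eqref{inflation} give
\[ X_j \lesssim_{\theta} K_j^{\epsilon/4} X_{j+1}^{1-\alpha} \left( K_j^{-\epsilon} Y \right)^{\alpha} \quad (0 \leq j<J), \qquad X_J \lesssim K_J^{-\epsilon} Y. \]
Consequently $X_j \lesssim_{J,\theta} K_j^{-e_j} Y$, where
\[ e_J = \epsilon, \qquad e_j = 2(1-\alpha)e_{j+1} + \alpha\epsilon - \epsilon/4. \]
If $e_{j+1} \geq \epsilon$, then $e_j - e_{j+1} \geq (1-\alpha)\epsilon - \epsilon/4 \geq \epsilon/4$. Thus $e_0 \geq J\epsilon/4$. The left side in the statement is $\lesssim X_0$ by \eqref{flat}, which finishes the proof.
\end{proof}

The broad and narrow terms will now be combined by induction on the dimension of $V$. Define
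\[ \Sigma_R G = \sum_K K^{\epsilon} \left( \mathcal{I}_{K,R}G + [\mathcal{M}_K G]_R \right), \]
where the sum is over dyadic $K \geq 1$ with $K^{2/\epsilon} \leq R$. By Minkowski's inequality, (W1) and (W2),
\begin{equation} \label{stable}
[\Sigma_{R'}G]_R \lesssim \Sigma_R G \quad (R' \leq R), \qquad \Sigma_R(mG) \lesssim \Sigma_R G,
\end{equation}
where $m(\xi) = \psi(R \dist(\xi,V'))$ for any affine plane $V'$. For the second inequality, note that $\mathcal{M}_K(mG) \leq |\check{m}| \ast \mathcal{M}_K G$, where $\check{m}$ is a finite measure decaying rapidly at scale $R$.

\begin{lemma} \label{onestep}
Let $0 \leq m \leq n$ and $\Gamma \geq 1$. There exists $R$ such that
\[ \Gamma [G]_R \leq \Sigma_R G \]
pointwise, whenever $G$ is $R$-concentrated on an affine plane of dimension at most $m$.
\end{lemma}

\begin{proof}
If $m=0$ and $R = K^{2/\epsilon}$, then $G_{\tau}$ is nonzero for $O(1)$ caps $\tau \in \mathcal{T}_K$. So $[G]_R \lesssim \mathcal{I}_{K,R}G$, and it suffices to take $K$ large.

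Let $m \geq 1$, and assume the lemma for $m-1$. The plane $V$ may be taken to have dimension exactly $m$. Let $C$ be a large constant, independent of $\Gamma$, and choose parameters in the following order. Take a dyadic $K_*$ with $K_*^{\epsilon} \geq C\Gamma$, and let $\kappa = C^{-1}K_*^{-2/\epsilon}$. Let $R_1$ be given by the lemma for $m-1$, with $C\Gamma$ in place of $\Gamma$. Let $\theta = (\kappa/R_1)^m$, and fix $J$ with $J\epsilon/4 \geq n(m+2)+1$. Take a dyadic $K_0$ sufficiently large in terms of all of these, and let $R = K_J^{2/\epsilon}$.

Suppose first that the restriction of $Q$ to $V_0$ has an eigenvalue of modulus at most $\kappa$. Let $e \in V_0$ be a corresponding unit eigenvector. Then $|\langle e,y \rangle| \leq \kappa|y|$ for $y \in V_0$, and in particular $|Q(e)| \leq \kappa$. Hence one of $\pm\sqrt2 e$ is within $O(\kappa)$ of some $\eta_{\vartheta}$, and $\langle \xi, \eta_{\vartheta} \rangle$ varies by $O(\kappa)$ on the support of $\widehat{G}$. This means that $G = m_HG$ for one of the multipliers defining $\mathcal{M}_{K_*}$. Therefore $[G]_R \lesssim [\mathcal{M}_{K_*}G]_R$ by (W1), which is enough.

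Suppose now that all the eigenvalues exceed $\kappa$ in modulus. For each $\sigma \in \mathcal{T}_{K_0}$ with $G_{\sigma} \neq 0$, choose $\xi_{\sigma} \in V$ within $O(1/K_0)$ of $\sigma$, and let $b_{\sigma} = [G_{\sigma}]_{2,K_0}$. Call $(\sigma_0, \dotsc, \sigma_m)$ \emph{transverse} if each $\xi_{\sigma_i}$ with $i \geq 1$ is at distance greater than $1/R_1$ from the affine span of its predecessors. For such a tuple,
\[ |\det(\nu(\xi_{\sigma_0}), \dotsc, \nu(\xi_{\sigma_m}))| \geq \kappa^m R_1^{-m} = \theta. \]

Fix $z$. Choose $\sigma_0, \sigma_1, \dotsc$ successively, each maximising $b_{\sigma}(z)$ subject to the distance condition, and stop at $\sigma_m$ or when no cap is available. Let $V'$ be the affine span of the chosen points, omitting $\xi_{\sigma_m}$, so that $\dim V' \leq m-1$. Let $m' = \psi(R_1 \dist(\cdot,V'))$. If $\dist(\xi_{\sigma},V') \leq 1/R_1$, then $(1-m')G_{\sigma} = 0$. For any other $\sigma$, the choice of $\sigma_m$ gives
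\[ b_{\sigma}(z) \leq \prod_{i=0}^m b_{\sigma_i}(z)^{\frac{1}{m+1}}. \]
Also $|(1-m')G_{\sigma}| \lesssim b_{\sigma}(z)$ on $B = B(z,R_1)$, since $\widehat{G_{\sigma}}$ is supported in a ball of radius $O(1/K_0)$ and $R_1 \leq K_0$. Therefore
\[ \Big( \frac{1}{|B|} \int_B |G|^p \Big)^{1/p} \lesssim [m'G]_{R_1}(z) + K_0^n \sum_{\text{transverse}} \ \prod_{i=0}^m b_{\sigma_i}(z)^{\frac{1}{m+1}}. \]
The function $m'G$ is $R_1$-concentrated on $V'$. By the inductive hypothesis and \eqref{stable}, the first term is $\lesssim (C\Gamma)^{-1}\Sigma_{R_1}G(z)$, a bound which no longer involves $V'$. Apply $[\cdot]_R$ to both sides, and use Lemma \ref{broad} for each of the $O(K_0^{n(m+1)})$ transverse tuples. By (W1), (W2) and \eqref{stable},
\[ [G]_R \lesssim \left( \frac{1}{C\Gamma} + C_{J,\theta} K_0^{n(m+2) - J\epsilon/4} \right) \Sigma_R G, \]
with an implicit constant depending only on $n$, $p$ and $\epsilon$. The choices of $C$, $J$ and $K_0$ close the induction.
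\end{proof}

Iterating Lemma \ref{onestep} and Theorem \ref{majority} gives the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Let $D(\delta)$ be the best constant in $\|F\|_p \leq D(\delta)\Delta_{\delta^{1/2}}(F)$, for $\widehat{F}$ supported in $\mathcal{P}_{\delta}$. It suffices to show that $D(\delta) \lesssim \delta^{-3\epsilon}$.

For $\delta^{1/2} \leq \rho \leq 1$, Lorentz rescaling gives
\begin{equation} \label{rescale}
\Delta_{\rho}(F) \leq D(\delta/\rho^2) \Delta_{\delta^{1/2}}(F).
\end{equation}
To see this, let $\{m_{\omega}\}$ be admissible at radius $\rho$, and let $\omega = \xi_0 + \rho g \overline{B(0,1)}$. The affine change of variables
\[ \xi = \xi_0 + \rho g\zeta, \qquad \lambda = Q(\xi_0) + 2\rho \langle \xi_0, g\zeta \rangle + \rho^2\lambda' \]
takes the Fourier support of $m_{\omega}F$ into $\mathcal{P}_{\delta/\rho^2}$. It takes Lorentz balls of radius $\delta^{1/2}$ to those of radius $\delta^{1/2}/\rho$. Hence
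\[ \|m_{\omega}F\|_p \leq D(\delta/\rho^2) \Delta_{\delta^{1/2}}(m_{\omega}F). \]
If each $m_{\omega}$ is multiplied by its own family admissible at radius $\delta^{1/2}$, the products again form such a family. So $\sum_{\omega} \Delta_{\delta^{1/2}}(m_{\omega}F)^2 \leq \Delta_{\delta^{1/2}}(F)^2$, and \eqref{rescale} follows.

Let $\Gamma$ be a large constant, and let $R$ be given by Lemma \ref{onestep} with $m=n$. For $\delta \geq 1/(4R)$, the Cauchy--Schwarz inequality gives $D(\delta) \leq C_*$, for some $C_*$ depending on $R$. Let $\delta < 1/(4R)$, and assume by induction that $D(\delta') \leq C_* (\delta')^{-3\epsilon}$ for $4\delta \leq \delta' \leq 1$. Take $L^p$ norms in Lemma \ref{onestep} and apply Theorem \ref{majority}. With $S = K^{1/\epsilon}$, and all radii halved at the cost of a constant, this gives
\[ \Gamma \|F\|_p \lesssim \sum_K \left( K^{\epsilon} \Delta_{1/(2K)}(F) + K^{2\epsilon} \Delta_{1/(2K^{1/2})}(F) + K^{\epsilon}S^{2\epsilon} \Delta_{1/(2S)}(F) \right). \]
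Each radius $\rho$ here satisfies $\delta^{1/2} \leq \rho \leq 1/2$. By \eqref{rescale} and the inductive assumption,
\[ \Gamma D(\delta) \lesssim C_* \delta^{-3\epsilon} \sum_K \left( K^{-5\epsilon} + K^{-\epsilon} + K^{\epsilon}S^{-4\epsilon} \right) \lesssim C_* \delta^{-3\epsilon}, \]
since the sum is dyadic. The implicit constants do not depend on $\Gamma$, so the induction closes for $\Gamma$ large enough.
\end{proof}

The following shows that the family in Theorem \ref{main} cannot be chosen in advance. To the author's recollection, an obstruction of this kind is already pointed out in \cite{GMO}, and no novelty is claimed for it.

\begin{proposition} \label{fixed}
Suppose that a single family, admissible at radius $\delta^{1/2}$, satisfies \eqref{maineq} with constant $D$ in place of $C_{n,p,\epsilon}\delta^{-\epsilon}$, for all $F$ with Fourier support in $\mathcal{P}_{\delta}$. Then $D \gtrsim \delta^{-1/(8r)}$.
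\end{proposition}

\begin{proof}
Let $\Omega = \xi_0 + \frac{1}{10}\delta^{1/2}\Omega_{\vartheta,\delta^{-1/2}}$ with $|\xi_0| \leq 1/2$. Let $\widehat{F}$ be the indicator function of $\mathcal{P}_{\delta} \cap (\Omega \times \mathbb{R})$. This set lies in a parallelepiped of comparable volume, so $\|F\|_p \gtrsim (\delta|\Omega|)^{1/p'}$. The Hausdorff--Young and H\"older inequalities, applied to each $m_{\omega}F$, give
\begin{equation} \label{test}
1 \lesssim \frac{D^2}{|\Omega|} \int_{\Omega} \sum_{\omega} m_{\omega}(\xi) \left( \frac{|\omega \cap \Omega|}{|\Omega|} \right)^{1/r} d\xi.
\end{equation}
If $|\omega \cap \Omega| \geq \delta^{1/4}|\Omega|$, then $\omega$ contains a segment of length $\gtrsim \delta^{1/4}$ parallel to $\eta_{\vartheta}$. Any $y,y' \in \omega - \omega$ satisfy $|\langle y,y' \rangle| \leq 4\delta$. So for fixed $\omega$, such directions $\vartheta$ lie in a set of diameter $O(\delta^{1/4})$. Averaging \eqref{test} over $\xi_0$ and $\vartheta$ yields $1 \lesssim D^2( \delta^{1/(4r)} + \delta^{(n-2)/4})$.
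\end{proof}

\section{Strichartz inequalities on Lorentzian tori}

In this section implicit constants may also depend on $P$. The first lemma describes the sets counted by $M_P(N,T)$.

\begin{lemma} \label{box}
Let $s>0$, and let $E \subseteq \mathbb{R}^n$ be a finite set containing $0$, with $|Q(\xi-\xi')| \leq s^2$ for all $\xi,\xi' \in E$. Let $l = \max_{\xi \in E} |\xi|$ and $L = \max\{1,l/s\}$. Then $E \subseteq 5s\,\Omega_{\vartheta,L}$ for some $\vartheta$.
\end{lemma}

\begin{proof}
The case $l \leq s$ is clear. Otherwise, choose $\vartheta$ so that a longest vector $\xi^0 \in E$ has null coordinates $(u_0,v_0,0)$ with $|u_0| \geq l$. Then $|v_0| \leq s^2/l$. Let $\xi = (u,v,w) \in E$, so that $|u| \leq 2l$. By polarisation,
\[ |uv_0 + vu_0| = 2|\langle \xi, \xi^0 \rangle| \leq 3s^2. \]
Hence $|v| \leq 5s^2/l$, and $|w|^2 \leq s^2 + |uv| \leq 11s^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strichartz}]
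Write $P(k) = Q(Ak)$ with $A$ invertible, let $M = M_P(N,T)$, and denote the exponential sum by $f(x,t)$.

For the upper bound, choose $N' \sim N$ so that $\xi_k = Ak/N'$ satisfies $|\xi_k| \leq 1/2$ whenever $|k| \leq N$. Let $\delta = c/(TN'^2)$, where $c$ is a small constant depending on $P$. Let $\Psi$ be a Schwartz function with $|\Psi| \geq 1$ on $B(0,2)$ and $\supp \widehat{\Psi} \subseteq B(0,1/10)$, and set
\[ F(y,t) = \Psi(\delta y, \delta t) \sum_{|k| \leq N} a_k e^{2\pi i (\xi_k \cdot y + tQ(\xi_k))}. \]
Then $\widehat{F}$ is supported in $\mathcal{P}_{\delta}$, in disjoint balls of radius $\delta/10$ around the points $(\xi_k,Q(\xi_k))$. By orthogonality and periodicity,
\[ \|F\|_2^2 \sim \delta^{-(n+1)} \|a\|_2^2, \qquad \|F\|_p^p \gtrsim \frac{\delta^{-(n+1)}}{T} \int_0^T \int_{\mathbb{T}^n} |f|^p. \]
Let $\{m_{\omega}\}$ be given by Theorem \ref{main}. If the balls of $k$ and $k'$ both meet $\omega \times \mathbb{R}$, then $|Q(\xi_k - \xi_{k'})| \lesssim \delta$, so $|P(k-k')| \leq 1/T$ for small $c$. The Fourier support of $m_{\omega}F$ therefore has measure $\lesssim M\delta^{n+1}$, and
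\[ \sum_{\omega} \|m_{\omega}F\|_p^2 \lesssim (M\delta^{n+1})^{1/r} \sum_{\omega} \|m_{\omega}F\|_2^2 \lesssim M^{1/r} \delta^{-2(n+1)/p} \|a\|_2^2. \]
Substituting this into \eqref{maineq} proves the upper bound.

For the lower bound, let $E$ be a set attaining $M$, and let $k_0 \in E$. By Lemma \ref{box}, $A(E-k_0)$ lies in $\Omega = 5T^{-1/2}\Omega_{\vartheta,L}$, for some $\vartheta$ and $L$ such that $\Omega$ has diameter $O(N)$. Let $\phi$ be a bump function equal to $1$ on $\Omega$ and adapted to $2\Omega$, and let $a_k = \phi(Ak)$. For $0 \leq t \leq T$, the function $\phi e^{2\pi i tQ}$ is also a bump function adapted to $2\Omega$. By Poisson summation, $\|f(\cdot,t)\|_{L^1(\mathbb{T}^n)} \lesssim 1$. Since $\|f(\cdot,t)\|_2 = \|a\|_2 \geq M^{1/2}$, H\"older's inequality gives
\[ \|f(\cdot,t)\|_p \gtrsim \|a\|_2^{2/p'} \geq M^{\frac12 - \frac1p} \|a\|_2. \]
The sequence $a$ is supported in $|k| \leq CN$. Finally $\mathcal{S}_P(CN,T) \lesssim \mathcal{S}_P(N,T)$, by the triangle inequality and Galilean invariance.
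\end{proof}

The generic case needs two known facts from the geometry of numbers.
\begin{enumerate}
\item[(G1)] For any bounded set $B \subseteq \mathbb{R}^n$ and $1 \leq s<n$, the function $\Lambda \mapsto \#(\Lambda \cap B)$ is in $L^s$ of the invariant probability measure on unimodular lattices \cite[Lemmas 3.1 and 3.10]{EMM}.
\item[(G2)] For almost every $P$, every $\epsilon>0$ and all sufficiently large $V$, there is a nonzero $k \in \mathbb{Z}^n$ with $|k| \leq V$ and $|P(k)| \leq V^{2-n+\epsilon}$ \cite[Theorem 1.1]{AM}.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{examples}]
In (1), $M_P(N,2) = 1$. Theorem \ref{strichartz} gives the result for $p \leq \frac{2(n+2)}{n}$, and the rest follows by interpolation with the bound $N^{n/2}$ at $p=\infty$.

For (2), let $M_0 = (N^{n-2}/T)^{1/n}$. It must be shown that $M_P(N,T)$ equals $1+M_0$ up to factors $(NT)^{\epsilon}$. For the lower bound, assume that $M_0 \geq 1$, and apply (G2) with $V = N/M_0 \geq N^{2/n}$. Then $|P(k)| \leq N^{\epsilon}/(TM_0^2)$, so the progression $\{ jk : 0 \leq j \leq N^{-\epsilon}M_0 \}$ is one of the sets counted by $M_P(N,T)$.

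For the upper bound, write $P(k) = cQ(Ak)$ with $c>0$ and $\det A = 1$, and let $\Lambda = A\mathbb{Z}^n$. Null coordinates show that $\Omega_{\vartheta,L} \subseteq C\Omega_{\vartheta',L'}$ whenever $|\vartheta - \vartheta'| \leq 1/L$ and $L \sim L'$. It is therefore enough to consider dyadic $L$, and $O(L^{n-2})$ directions for each $L$. Each box is the image of a subset of a fixed ball under an element of $SL_n(\mathbb{R})$. By (G1), Chebyshev's inequality and the Borel--Cantelli lemma, almost every $\Lambda$ satisfies
\begin{equation} \label{count}
\#(\Lambda \cap C\Omega_{\vartheta,L}) \lesssim_{\Lambda,C,\epsilon} L^{\frac{n-2}{n} + \epsilon}
\end{equation}
for all $\vartheta$, $L \geq 1$, $C \geq 1$ and $\epsilon>0$.

By Lemma \ref{box}, $M_P(N,T) \leq \#X$ for some $X = \Lambda \cap s\Omega_{\vartheta,L}$ with $s \sim T^{-1/2}$ and $L \lesssim NT^{1/2}$. If $\#X \geq 2$, let $\xi$ be a longest vector of $X$ in the norm whose unit ball is $\Omega_{\vartheta,L}$. The sets $X + 3j\xi$ with $0 \leq j \leq 1/s$ are disjoint, and lie in $(s+3)\Omega_{\vartheta,L}$. By \eqref{count},
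\[ M_P(N,T) \lesssim 1 + T^{-1/2} \big( NT^{1/2} \big)^{\frac{n-2}{n} + \epsilon} \leq 1 + (NT)^{\epsilon} M_0. \qedhere \]
\end{proof}

\end{document}
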